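# Modularity of Noether–Lefschetz cycles for families of surfaces in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\to B$ be a smooth projective family of surfaces over an algebraically closed field of characteristic $p$. We prove that the generating series of its virtual Noether–Lefschetz cycles is a holomorphic modular form of weight $(c_2-3)/2$ with coefficients in the rational Chow group of $B$. Nothing is assumed about $p$, the geometric genus, or liftability. Our tools are Quot schemes of rank-two subsheaves of a trivial bundle and their behaviour under blowing-up.

## 1. Introduction

Let $B$ be a smooth connected quasi-projective variety over an algebraically closed field $k$. Let $\pi:X\to B$ be a smooth projective morphism whose fibres are connected surfaces, and $H$ a relatively ample line bundle. We write $K$, $\chi$ and $c_2=12\chi-K^2$ for the canonical class, the holomorphic Euler characteristic and the Euler number of a fibre.

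Each connected component $P$ of $\operatorname{Pic}_{X/B}$ is projective over $B$. It has a virtual class, defined by the relative tangent space $H^1(\mathcal O)$ and obstruction space $H^2(\mathcal O)$. The image of this class is the *Noether–Lefschetz cycle* $Z_P\in CH^{\chi-1}(B)$. For regular surfaces its codimension is $p_g$. Denoting by $\beta$ the class of a line bundle in $P$, we put, for $\mu\in\frac12\mathbb Z$,

$$\Theta_\mu(q)=\sum_{(\beta-K/2)H=\mu}(-1)^{\beta K}\,Z_P\;q^{\frac{\mu^2}{2H^2}-\frac{(\beta-K/2)^2}{2}}.\tag{1.1}$$

The exponents are non-negative by the Hodge index theorem. Each coefficient is a finite sum, because line bundles with a given Hilbert polynomial form a bounded family. We shall prove the following (Theorem 5.3).

> *In every characteristic, $\Theta_\mu$ is a holomorphic modular form of weight $(c_2-3)/2$ with coefficients in $CH^{\chi-1}(B)$.*

As an application, consider a complete $p_g$-dimensional family of surfaces with $\operatorname{Pic}^\tau=0$ whose Hodge bundle has top Chern class of non-zero degree. Then either the Picard number jumps, or $\rho=b_2$ for every fibre (Corollary 5.4).

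In characteristic $p$ there is no lattice $H^2(X_b,\mathbb Z)$ to which Poisson summation could be applied. We use instead the Quot schemes of rank-two subsheaves of $\mathcal O^{\oplus2}$. Torus localization expresses their integrals through the $Z_P$, and the absence of poles gives linear relations. Two difficulties arise. The coefficients are unknown integrals over Hilbert schemes, and divisors with $H^2\ne0$ contribute extra terms. By testing the relations on blowing-ups of a quadric, we express the coefficients through a Weierstrass function. Its discriminant then removes the extra terms.

We now describe earlier work. Over $\mathbb C$, modularity in cohomology follows from Kudla–Millson [KM]; see Maulik–Pandharipande [MP] and Garcia [Ga]. For K3 surfaces, modularity in the Chow group follows from Borcherds [Bo]. For general $p_g$ it is raised as a question by Greer–Tayou [GT]. Our proof does not use the characteristic, so it applies there as well. In characteristic $p$, the results we know pass through a lifting or through orthogonal Shimura varieties. They underlie the work of Maulik [Ma] and Maulik–Shankar–Tang [MST]; see also [HM]. For a general non-liftable family we know of no earlier modularity statement, even for the degrees of the $Z_P$.

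Several ideas below come from Donaldson theory.

- The reduction to Hilbert schemes by means of sections is due to Mochizuki [Mo]. Göttsche–Nakajima–Yoshioka [GNY2] related it to an elliptic curve.
- Elliptic functions arise from blowing-up in Fintushel–Stern [FS] and Nakajima–Yoshioka [NY].
- Isotropic classes and discriminant insertions appear in Göttsche–Zagier [GZ] and Moore–Witten [MW].

Virtual classes of Quot schemes of surfaces are studied in [OP]. As we recall it, the proof of Bloch's conjecture in [OAI] also obtains rational equivalences by localization on rank-two Quot schemes. No result of that paper is used here.

Section 2 gives the shape of the Hilbert scheme integrals, and Section 3 derives the relations. Section 4 identifies the universal series, and Section 5 proves modularity.

**Notation.** Chow groups have rational coefficients, and $\operatorname{eu}$ is the equivariant Euler class. We write $\langle E,F\rangle=R\pi_*R\mathcal Hom(E,F)$, and $E[a]$ denotes $E$ with $a$ added to its Chern roots. Intersection numbers and $\chi(\beta)$ are computed on a fibre.

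We assume $\chi\ge1$, since otherwise all $Z_P$ vanish. Pull-back along a smooth projective surjection $B'\to B$ is injective on Chow groups and preserves (1.1). Taking $B'=X$, we may therefore assume that $\pi$ has a section $\sigma$.

## 2. Integrals over Hilbert schemes

Let $a_1,a_2,t$ be variables of degree $1$ and $\lambda$ a variable of degree $2$. Put

$$\alpha=a_1-a_2,\quad h=-a_1-a_2,\quad r_i=a_i^2-t^2,\quad R=\mathbb Q[a_1,a_2,t,\alpha^{-1}]((\lambda)).$$

Let $T$ be a quasi-projective $B$-scheme, and let $L_1,L_2$ be line bundles on $X_T$ with first Chern classes $\beta_i$. Over the product of relative Hilbert schemes $\varpi:X_T^{[n_1]}\times_TX_T^{[n_2]}\to T$ we have universal ideals $I_1,I_2$. Let $\mathcal Z$ be the sum of the cycles of the two universal subschemes. Set

$$V=\mathcal O[t]\oplus\mathcal O[-t],\quad E_i^0=L_i^{-1}[a_i],\quad E_i=I_i\otimes E_i^0,\quad E=E_1\oplus E_2,$$

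$$M=\sum_i\langle E_i^0/E_i,V\rangle,\qquad M'=\sum_{i\ne j}\big(\langle E_i^0,E_j^0\rangle-\langle E_i,E_j\rangle\big).$$

Both classes have rank $2(n_1+n_2)$, and $M$ is the class of a vector bundle by Serre duality. Let $\gamma=\sum s_j\gamma_j$, where $\gamma_j\in CH(X)$ and the $s_j$ are formal variables. Define an operator on $CH(T)$ by

$$I(\gamma)=\sum_{n_1,n_2}\lambda^{n_1+n_2}\,\varpi_*\!\left(\frac{\operatorname{eu}(M)}{\operatorname{eu}(M')}\exp\pi_*(\gamma\mathcal Z)\right).$$

**Proposition 2.1.** *There is a series*

$$f(a_1,a_2,\lambda)\in\lambda\,\mathbb Q[a_1,a_2,t^2,\alpha^{-1}][[\lambda,c_1(T_\pi),c_2(T_\pi)]],$$

*homogeneous of degree $2$ and independent of $k$ and of all the data, such that*

$$I(\gamma)=\exp\pi_*f(a_1-\beta_1,\,a_2-\beta_2,\,\lambda e^\gamma).$$

*Proof.* We use the induction of Ellingsrud–Göttsche–Lehn [EGL, §§1–3], applied to two Hilbert schemes as in [GNY1]. It rests on three facts, which hold for smooth families in any characteristic.

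1. The nested Hilbert scheme is $\mathbb P(I_n)\to X^{[n]}\times X$. It is generically finite of degree $n+1$ over $X^{[n+1]}$.
2. On it, $I_n/I_{n+1}$ is the structure sheaf of the added point twisted by $\mathcal O(1)$.
3. The push-forward of $c_1(\mathcal O(1))^i$ is $(-1)^ic_i(-I_n)$.

By (2), adding a point changes $M$ and $M'$ by universal expressions in $\mathcal O(1)$ and in the classes $I_j,I_j^\vee,L_j,T_\pi$ at that point. It changes $\pi_*(\gamma\mathcal Z)$ by the value of $\gamma$ there.

Removing the points one at a time, we reach a universal expression in diagonals and Chern classes on a fibre power of $X_T$. Hence each homogeneous term of $\log I(\gamma)$ is a universal polynomial in the classes $\pi_*x$, where $x$ runs over the monomials in $\beta_1,\beta_2,\gamma,c_1(T_\pi),c_2(T_\pi)$.

The same induction gives the same polynomial for a disjoint union of affine planes with arbitrary torus weights, where $\pi_*$ is defined by localization. For such unions $\log I$ is additive. The values of any finitely many $\pi_*x$ form an additive semigroup which spans the ambient vector space and is therefore Zariski dense. So the polynomial is linear, and $\log I=\pi_*\tilde f$ for a universal series $\tilde f$.

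On a single plane, $\beta_i$ and $\gamma$ enter only through $a_i-\beta_i$ and $\lambda e^\gamma$. There $I$ is also even in $t$ and homogeneous of degree zero. This gives the assertion. ∎

Let $f_0$ be the part of $f$ containing no Chern class of $T_\pi$, and put

$$u=a_1a_2+\lambda\partial_\lambda f_0,\qquad u_2=(\lambda\partial_\lambda)^2f_0,\qquad U=\frac{\partial u}{\partial a_2}-\frac{\partial u}{\partial a_1}=\alpha+O(\lambda).$$

**Corollary 2.2.** *Suppose that $\sigma^*L_1$ and $\sigma^*L_2$ are trivial. If a polynomial $\Phi(c_2(\sigma^*E))$ is inserted in the integrand of $I(0)$, the result is*

$$I(0)\sum_{j\le\dim B}\nu_j\,\Phi^{(j)}(u),$$

*where $\nu_0=1$ and $\nu_j\in CH^{\ge j}(B)\otimes R$.*

*Proof.* We have $c_2(\sigma^*E)=a_1a_2+\pi_*([\sigma]\mathcal Z)$. Proposition 2.1 and the self-intersection formula give

$$\log\frac{I(s[\sigma])}{I(0)}=\sum_{j\ge1}\frac{s^j}{j!}\,\sigma^*\big(c_2(T_\pi)^{j-1}(\lambda\partial_\lambda)^jf\big).$$

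Apart from the term $s\lambda\partial_\lambda f_0$, the coefficient of $s^j$ has codimension at least $j$. Exponentiating proves the assertion. ∎

**Definition 2.3.** For divisor classes $\beta_1,\beta_2$ on a surface $S$, write $2\xi=\beta_1-\beta_2$ and $W=\beta_1+\beta_2-K$. Set

$$\begin{aligned}\Omega(\beta_1,\beta_2;\gamma)={}&\lambda^{\beta_1\beta_2}\,r_1^{-\chi(\beta_1)}r_2^{-\chi(\beta_2)}(-\alpha)^{\chi(2\xi)}\alpha^{\chi(-2\xi)}\\&\times\exp\int_S\Big(f(a_1-\beta_1,a_2-\beta_2,\lambda e^\gamma)+\gamma(a_1-\beta_1)(a_2-\beta_2)\Big).\end{aligned}$$

We omit $\gamma$ when it is zero.

By Riemann–Roch there are universal series $q,y,w,c,v,b,m$ such that

$$\Omega(\beta_1,\beta_2)=(-1)^{\chi(2\xi)}\,q^{-\xi^2/2}\,y^{-\xi W}\,w^{-\xi K}\,c^{-W^2}\,v^{-WK}\,b^{-K^2}\,m^{\chi}.\tag{2.1}$$

Up to factors $1+O(\lambda)\in R$, which have degree zero and are even in $t$, they are

$$q\sim\frac{\lambda^2r_1r_2}{\alpha^8},\quad y\sim\Big(\frac{r_1}{r_2}\Big)^{1/2},\quad w\sim1,\quad c\sim\frac{(r_1r_2)^{1/8}}{\lambda^{1/4}},$$

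$$v\sim\lambda^{-1/2},\quad b\sim\frac{(r_1r_2)^{-1/8}}{\lambda^{1/4}},\quad m\sim\frac{\alpha^2}{r_1r_2}.$$

A fractional power means the formal power of the displayed monomial times the binomial series of the remaining factor.

For a divisor class $D$, the choice $\gamma=sD+s'\,\mathrm{pt}$ multiplies (2.1) by

$$\exp\big(s'u+s(D\xi)U+s\,l+\tfrac12s^2D^2u_2\big),\tag{2.2}$$

where $l\in R$ depends only on $DW$ and $DK$.

## 3. Subsheaves of a trivial bundle

Let $\Lambda$ be a line bundle on $X$. Assume either that $\Lambda H>2KH$ or that all fibres have $p_g=0$. Let $Q_n\to B$ be the projective scheme of rank-two subsheaves $E\subset V=\mathcal O^{\oplus2}$ on fibres, with $\det E\cong\Lambda^{-1}$ and $c_2(E)=n$. The group $\mathbb G_m$ acts on $V$ with weights $t,-t$.

**Lemma 3.1.** *The scheme $Q_n$ has an equivariant perfect obstruction theory over $B$ with virtual tangent class $\langle E,V\rangle-\langle E,E\rangle+\langle\mathcal O,\mathcal O\rangle-1$.*

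*Proof.* The derived Quot scheme has tangent complex $R\operatorname{Hom}(E,V/E)$. This lies in degrees $0$ and $1$, because $\operatorname{Hom}(V/E,E\otimes K)=0$.

Take the derived fibre of its determinant map to the derived Picard scheme. The tangent map of the determinant is the trace [STV]. So the fibre is quasi-smooth provided that $\operatorname{Ext}^1(E,V/E)\to H^2(\mathcal O)$ is surjective. The dual of this map is

$$H^0(K)\to\operatorname{Hom}(E,E\otimes K)\to\operatorname{Ext}^1(V/E,E\otimes K).$$

A non-zero form $\omega$ in its kernel satisfies $\omega V\subset E\otimes K$. Taking determinants gives $\Lambda H\le2KH$, contrary to our assumption. ∎

For $\Phi\in\mathbb Q[t,\lambda,h,u]$, let $\Phi(E)$ be obtained by substituting $-c_1(\sigma^*E)$ for $h$ and $c_2(\sigma^*E)$ for $u$. Let $\mathcal I_\Lambda(\Phi;\gamma)$ be the component in $CH^{\chi-1}(B)$ of the push-forward of

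$$\sum_n\lambda^n\,\Phi(E)\exp\pi_*(\gamma\,c_2(E))\cap[Q_n]^{\rm vir}.$$

Since $Q_n$ is proper over $B$,

$$\mathcal I_\Lambda(\Phi;\gamma)\ \text{ contains no negative power of }t.\tag{3.1}$$

For a component $P$ of $\operatorname{Pic}_{X/B}$, let $\operatorname{Div}_P$ be the scheme of pairs of effective divisors $(D_1,D_2)$ with $\mathcal O(D_1)\in P$ and $\mathcal O(D_1+D_2)\cong\Lambda$. Write $\beta_i$ for their classes and $h_i=c_1(\sigma^*\mathcal O(D_i))$. From now on we put

$$a_1=t-h_1,\qquad a_2=-t-h_2.$$

This embeds $R$ in $\mathbb Q[t^{\pm1}][[h_1,h_2]]((\lambda))$, and $r_i$ becomes $h_i$ times a unit. We write $\operatorname{Res}$ for the coefficient of $h_1^{-1}h_2^{-1}$.

**Proposition 3.2.** *The class $\mathcal I_\Lambda(\Phi;\gamma)$ is a sum of contributions from the schemes $\operatorname{Div}_P$, with the following properties.*

*(i) If $H^2$ of both line bundles vanishes at every point of $P$, the contribution is $Z_P\operatorname{Res}\big(\Phi\,\Omega(\beta_1,\beta_2;\gamma)\big)$.*

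*(ii) Suppose that $h_i^{N_0}=0$ on $\operatorname{Div}_P$ for some $i$. Let $\Phi_0\in\mathbb Q[t,\lambda,h,u]$ be divisible by $r_1r_2$ in $R$. Then the contribution to $\mathcal I_\Lambda(\Phi_0^N;0)$ is zero for $N\ge N_0+\dim B$.*

*Proof.* The virtual localization formula expresses $[Q_n]^{\rm vir}$ as the push-forward of the virtual class of the fixed locus, divided by the Euler class of the virtual normal bundle. See [GP], and [AKLPR] for arbitrary fields.

A fixed subsheaf has the form $I_1(-D_1)\oplus I_2(-D_2)$. By Fogarty's decomposition of the Hilbert scheme of a surface [Fo], the fixed locus is the disjoint union of the schemes

$$\operatorname{Div}_P\times_BX^{[n_1]}\times_BX^{[n_2]},\qquad n=\beta_1\beta_2+n_1+n_2 .$$

We are thus in the situation of Section 2, with $T=\operatorname{Div}_P$ and with $L_i$ the Poincaré bundles normalized along $\sigma$.

The virtual tangent class is the sum of its value at $n_1=n_2=0$ and of $T_\varpi-M+M'$. On a quasi-projective scheme, a virtual class depends only on the scheme and on the $K$-class of the virtual tangent bundle. This is Siebert's formula [Si], a Segre class identity valid over any field. It follows that integration over the Hilbert schemes gives exactly the integrals of Section 2.

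For (ii), apply Corollary 2.2. Every derivative of $\Phi_0^N$ that occurs is divisible by $(h_1h_2)^{N_0}$.

In case (i), represent $R\pi_*L_i$ by a complex $A_i\to A_i'$ of vector bundles on $P$. Then $\operatorname{Div}_P$ is the zero locus of a section of $A_1'(1,0)\oplus A_2'(0,1)$ on the product over $P$ of the bundles of lines in $A_1$ and $A_2$. The virtual tangent classes of the two descriptions agree. Hence $[\operatorname{Div}_P]^{\rm vir}$ is the localized Euler class of this section applied to the pull-back of $[P]^{\rm vir}$.

The class $[P]^{\rm vir}$ already has codimension $\chi-1$ over $B$. We may therefore discard all classes of positive codimension on $P$. Integration then becomes $\operatorname{Res}\,h_1^{-\chi(\beta_1)}h_2^{-\chi(\beta_2)}(\,\cdot\,)$. The inverse Euler class of the normal bundle at $n_1=n_2=0$ becomes

$$(-t-a_1)^{-\chi(\beta_1)}(t-a_2)^{-\chi(\beta_2)}(-\alpha)^{\chi(2\xi)}\alpha^{\chi(-2\xi)}.$$

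Now Proposition 2.1 and Corollary 2.2 give (i). ∎

## 4. Blowing-ups and the Weierstrass function

Blow up a point of a surface, with exceptional curve $e$. For $j\in\mathbb Z$ put

$$\Gamma_j(s)=\sum_{j_1+j_2=j}\frac{\Omega(\beta_1-j_1e,\ \beta_2-j_2e;\ \gamma+se)}{\Omega(\beta_1,\beta_2;\gamma)}.$$

Setting $n=(j_1-j_2)/2$ in (2.1) and (2.2), we find

$$\Gamma_j(s)=b\,c^{(j+1)^2}v^{-j-1}\exp\big(l_js-\tfrac12u_2s^2\big)\sum_{n\in\mathbb Z+j/2}(-1)^{2n^2+n}q^{n^2/2}\big(y^{j+1}w^{-1}\exp(sU)\big)^n\tag{4.1}$$

for some $l_j\in R$. In particular, $\Gamma_j$ is independent of the surface and of $\beta_i,\gamma$. At $s=0$ the summand $(j_1,j_2)$ begins with

$$\pm\lambda^{-j_1j_2}\,r_1^{j_1(j_1+1)/2}\,r_2^{j_2(j_2+1)/2}\,\alpha^{-(j_1-j_2)^2}.$$

Hence the coefficient of $s^i$ in $\Gamma_j$ belongs to $R$ and has degree $i+j$. Let $\mathcal R\subset R$ be the $\mathbb Q$-algebra generated by these coefficients and by $t,\lambda^{\pm1},h,u$.

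**Lemma 4.1.** *Let $G\in\mathcal R$ be homogeneous, with $G=O(\lambda^n)$. If $\deg G<2n$, then $G=0$. If $\deg G=2n$, then $G\in\mathbb Q\lambda^n$.*

*Proof.* Let $F,F'$ be the rulings of $\mathbb P^1\times\mathbb P^1$. Blow up distinct points, and take $B=\operatorname{Spec}k$ and $\Lambda=dF-\sum j_ie_i$ with $d\geq0$.

Every effective summand of $\Lambda$ has the form $d'F+\sum n_ie_i$ with $d'\ge0$. All classes of this form have $H^2=0$. Therefore (3.1) and Proposition 3.2(i) show that, for every $G\in\mathcal R$,

$$\operatorname{Res}\Big(G\sum_{d_1+d_2=d,\ d_i\ge0}\Omega(d_1F,d_2F;sF')\Big)\ \text{ contains no negative power of }t.\tag{4.2}$$

The $\lambda$-expansion of $\Omega(d_1F,d_2F;sF')$ begins with

$$(-1)^{d+1}\alpha^2\,r_1^{-d_1-1}r_2^{-d_2-1}\exp\big(-s(d_1a_2+d_2a_1)\big).$$

Suppose that $G\neq0$, and let $g$ be its first non-zero coefficient as a series in $\lambda$. Take $d$ to be the order of vanishing of $g$ at $h_1=h_2=0$. The lowest part of $g$ is then

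$$t^{\deg g-d}\sum_{d_1+d_2=d}g_{d_1d_2}h_1^{d_1}h_2^{d_2},$$

with rational numbers $g_{d_1d_2}$, not all zero. The corresponding $\lambda$-coefficient of (4.2) is

$$2^{-d}\,t^{\deg g-2d}\sum_{d_1+d_2=d}\pm g_{d_1d_2}\exp\big(st(d_1-d_2)\big).$$

By the Vandermonde determinant, the coefficient of $s^i$ is non-zero for some $i\le d$. Thus (4.2) gives $\deg g\ge d\geq 0$, which proves the first assertion.

For the second, subtract a rational multiple of $\lambda^n$ so that the coefficient of $\lambda^n$ vanishes at $h_1=h_2=0$. The inequality $\deg g\ge d$ then forces the difference to be zero. ∎

We recall some classical functions, with $q=e^{2\pi i\tau}$. Let $\eta$ be Dedekind's function, and let

$$\vartheta_1(x)=\sum_{n\in\mathbb Z+1/2}(-1)^{n-1/2}q^{n^2/2}e^{nx},\qquad\vartheta_4(x)=\sum_{n\in\mathbb Z}(-1)^nq^{n^2/2}e^{nx}.$$

Let $\wp$ be the Weierstrass function of the lattice $2\pi i(\mathbb Z+\mathbb Z\tau)$, and put $\tilde\wp(x)=\wp(x+\pi i\tau)$. Then $\vartheta_1'(0)=\eta^3$ and $\tilde\wp'(0)=0$. Moreover,

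$$\tilde\wp(x)=-(\log\vartheta_4)''(x)+\frac{\vartheta_1'''(0)}{3\vartheta_1'(0)}=\frac1{12}+q^{1/2}(e^x+e^{-x})+O(q),\tag{4.3}$$

$$\tilde\wp''(0)=\frac{2\eta^{12}}{\vartheta_4(0)^4},\qquad\wp(x)-\tilde\wp(0)=\Big(\frac{\eta^3\vartheta_4(x)}{\vartheta_4(0)\vartheta_1(x)}\Big)^2,\qquad\wp'(x)=-\frac{\eta^9\vartheta_1(2x)}{\vartheta_1(x)^4}.\tag{4.4}$$

We substitute the universal series $q$ of (2.1) in these functions, and put

$$\wp_i=U^{i+2}\,\tilde\wp^{(i)}(\log y)\qquad(i=0,1,2).$$

These are elements of $R$, since $q^{1/2}y\sim\lambda r_1\alpha^{-4}$ and $q^{1/2}y^{-1}\sim\lambda r_2\alpha^{-4}$.

**Proposition 4.2.** *We have*

$$w=1,\qquad v=\lambda^{-1/2},\qquad b=\frac1{U\eta^3},\qquad c=\frac{U\eta^3}{\lambda^{1/2}\,\vartheta_4(\log y)}.$$

*Furthermore, for some $\kappa_0,\kappa_2\in\mathbb Q$,*

$$\wp_0=\tfrac1{12}(h^2-4u)+\kappa_0\lambda,\qquad\wp_1=-\lambda h,\qquad\wp_2=\lambda(h^2-2u-2t^2)+\kappa_2\lambda^2.$$

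*Proof.* We apply Lemma 4.1 to (4.1) repeatedly.

The element $\Gamma_{-1}(0)$ has degree $-1$ and no negative power of $\lambda$, so it is zero. Hence $\vartheta_1(\log w)=0$, and so $w=1$.

Each of $-\Gamma_{-1}'(0)$, $\Gamma_0(0)$ and $\lambda\Gamma_{-2}(0)$ has degree zero and is $1+O(\lambda)$. All three therefore equal $1$, that is,

$$bU\eta^3=bcv^{-1}\vartheta_4(\log y)=\lambda\,bcv\,\vartheta_4(\log y)=1.$$

This gives $v$, $b$ and $c$.

The Taylor coefficients of $\log\Gamma_0(s)$ and $\log(-\Gamma_{-1}(s)/s)$ now lie in $\mathcal R$. By (4.3), the difference of their second derivatives at $0$ is $-\wp_0$. The third and fourth derivatives of $\log\Gamma_0$ at $0$ are $-\wp_1$ and $-\wp_2$. Hence $\wp_i\in\mathcal R$, and it has degree $i+2$. Again by (4.3),

$$\wp_0=\frac{\alpha^2}{12}+O(\lambda),\quad\wp_1=\lambda\frac{r_1-r_2}{\alpha}+O(\lambda^2),\quad\wp_2=\lambda(r_1+r_2)+O(\lambda^2).$$

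These agree with the stated polynomials to the indicated orders. Lemma 4.1, applied to the differences, finishes the proof. ∎

**Corollary 4.3.** *The series $\Delta=U^{12}\eta^{24}$ belongs to $\mathbb Q[t,\lambda,h,u]$ and is divisible by $r_1r_2$ in $R$.*

*Proof.* The Weierstrass equation gives $g_2=12\tilde\wp^2-2\tilde\wp''$ and $g_3=4\tilde\wp^3-g_2\tilde\wp-\tilde\wp'^2$. Since $\eta^{24}=g_2^3-27g_3^2$, the series $\Delta$ is a polynomial in $\wp_0,\wp_1,\wp_2$. It is divisible by $q$, and hence by $r_1r_2$. ∎

## 5. Modularity

Put $z_1=\lambda c^4y$ and $z_2=\lambda c^4y^{-1}$. Then $z_i\sim r_i$, so $z_i$ is $h_i$ times a unit of $\mathbb Q[t^{\pm1}][[h_1,h_2,\lambda]]$. We use $z_1,z_2$ as coordinates in place of $h_1,h_2$, with Jacobian $J=\partial(z_1,z_2)/\partial(h_1,h_2)$.

We call the locus $z_1=z_2=z$ the *diagonal*. On it $y=1$. For a Laurent series $\Psi$, change of variables in the residue gives

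$$\sum_{d_1+d_2=d}\operatorname{Res}\big(\Psi z_1^{-d_1}z_2^{-d_2}\big)=\text{the coefficient of }z^{d-2}\text{ in }(\Psi/J)|_{\rm diag}.\tag{5.1}$$

Let $F$ be a class with $F^2=F\xi=0$ and $FW=2$. Then $FK$ is even, and (2.1) and Proposition 4.2 give

$$\Omega(\beta_1+d_1F,\beta_2+d_2F)=\big((-1)^{FK/2}\lambda^{1+FK/2}\big)^{d_1+d_2}\,z_1^{-d_1}z_2^{-d_2}\,\Omega(\beta_1,\beta_2).\tag{5.2}$$

**Lemma 5.1.** *The diagonal is the locus $h=0$. On it,*

$$\wp_2=2\lambda z,\qquad J=-U^2,\qquad m=\lambda^2U^{-6}\eta^{-24},\qquad t^2\in\mathbb Q[\wp_0,\wp_2,\lambda^{\pm1}].$$

*Proof.* On the diagonal, $-\lambda h=\wp_1=U^3\tilde\wp'(0)=0$. Both loci are smooth formal divisors, so they coincide. By (4.4) we have $\wp_2=2\lambda^2c^4=2\lambda z$ there. The assertion about $t^2$ follows by eliminating $u$ in Proposition 4.2.

Differentiating $\wp_1=-\lambda h$ at a point of the diagonal gives $2z\,d\log y=-U\,dh$. The formula for $\wp_2$ gives $dz\equiv-du$ modulo $dh$. Hence

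$$dz_1\wedge dz_2=-2z\,dz\wedge d\log y=-U\,du\wedge dh=-U^2\,dh_1\wedge dh_2 .$$

Finally, on $\mathbb P^1\times\mathbb P^1$ we have $\Omega(0,0)=-c^{-8}v^8b^{-8}m$. So, on the diagonal,

$$z^2\,\Omega(0,0)/J=\lambda^{-2}U^6\eta^{24}m=1+O(\lambda).$$

By (4.2), (5.1) and (5.2), this series lies in $\mathbb Q[t][[z,\lambda]]$. It has degree zero, so it equals $1$. ∎

Let $F,W$ be line bundles on $X$ with $F^2=0$, $FH>0$ and $FW=2$. For a component $P$ of class $\beta$, put $\xi=\beta-(K+W)/2$. Tensoring with $F$ preserves $Z_P$. When $\xi F=0$, it also preserves $\xi^2$ and the parity of $\chi(2\xi)$. We may thus define

$$\Theta_{F,W}(q)=\sum_{\xi F=0,\ \mathrm{mod}\ F}(-1)^{\chi(2\xi)}\,Z_P\,q^{-\xi^2/2}.$$

We choose the representatives with $0\le\xi W<2$. The orthogonal complement of $F$ and $W$ is negative definite, so only finitely many representatives have $-\xi^2$ below a given bound.

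**Proposition 5.2.** *After applying any linear functional on $CH^{\chi-1}(B)$, the series*

$$\big(\vartheta_4(0)/\eta^3\big)^{W^2}\,\eta^{3K^2}\,\Theta_{F,W}$$

*is a weakly holomorphic modular form of weight $6\chi-2+K^2-W^2$ for $\Gamma^0(2)$.*

*Proof.* We suppress the functional from the notation. Choose $d_0$ such that $\Lambda_d=K+W+dF$ satisfies $\Lambda_dH>2KH$ for all $d\ge d_0$.

*Step 1.* We claim that, for $N$ sufficiently large and all $d\ge d_0$,

$$\mathcal I_{\Lambda_d}(\Delta^N;0)=\sum_{(\beta_1-\beta_2)F=0}Z_P\operatorname{Res}\big(\Delta^N\Omega(\beta_1,\beta_2)\big),\qquad\beta_1+\beta_2=\Lambda_d.\tag{5.3}$$

Call $P$ *small* if $\beta_iH\le|KH|$ for some $i$. Effective divisors of such degree form a quasi-projective scheme independent of $d$. So $h_i^{N_0}=0$ on $\operatorname{Div}_P$ for some $N_0$ independent of $d$ and $P$. By Corollary 4.3 and Proposition 3.2(ii), small components contribute zero for large $N$. Proposition 3.2(i) applies to all the other components.

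Put $\zeta_i=\beta_i-K/2$, so that $\chi(\beta_i)=\chi-K^2/8+\zeta_i^2/2$. The numbers $\zeta_1F$ and $\zeta_2F$ are integers with sum $2$. The residue of $\Delta^N\Omega(\beta_1,\beta_2)$ vanishes as soon as $N\ge\chi(\beta_i)$ for some $i$. It remains to bound some $\zeta_i^2$, independently of $d$, in the following two cases.

- Suppose that $P$ is not small and $\zeta_1F\ne\zeta_2F$. Then $\zeta_iF\le0$ for some $i$, while $\zeta_iH>0$. The Hodge index theorem gives $\zeta_i^2\le0$.
- Suppose that $\beta_iH\le|KH|$ and $\zeta_iF=1$. If $\zeta_i^2>0$, then $0<\zeta_iH\le2|KH|$. Hence $\zeta_i^2\le4(KH)^2/H^2$.

This proves (5.3).

*Step 2.* Group the terms of (5.3) into orbits under tensoring with $F$. By (5.1) and (5.2), up to sign and a power of $\lambda$, the right side of (5.3) is the coefficient of $z^{d-2}$ in

$$G=\Big(\Delta^NJ^{-1}\sum_{\xi F=0,\ \mathrm{mod}\ F}Z_P\,\Omega(\beta,K+W-\beta)\Big)\Big|_{\rm diag}.$$

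Increase $N$ so that the $z$-order of $G$ is at least $\max(0,d_0-2)$. Then (3.1) shows that $G$ contains no negative power of $t$. It is homogeneous, and its $\lambda$-order is bounded below. Therefore

$$G\in\mathbb Q[t,z,\lambda^{\pm1}].$$

On the other hand, (2.1), Proposition 4.2 and Lemma 5.1 give $G=-\lambda^aU^\kappa g(q)$ for an integer $a$, where

$$g=\big(\vartheta_4(0)/\eta^3\big)^{W^2}\eta^{3K^2+24(N-\chi)}\,\Theta_{F,W},\qquad\kappa=12N-6\chi-2+K^2-W^2.$$

*Step 3.* On the diagonal, both $G$ and $z$ are series in $\lambda$ with coefficients in $\mathbb Q[\alpha^{\pm1},t^2]$. So the polynomial $G$ is even in $t$. Lemma 5.1 then gives

$$U^\kappa g(q)\in\mathbb Q\big[U^2\tilde\wp(0),\,U^4\tilde\wp''(0),\,\lambda^{\pm1}\big].$$

We have $U\sim\alpha$ and $q^{1/2}/\lambda\sim(\alpha^2/4-t^2)\alpha^{-4}$. These two leading terms are algebraically independent. Hence $U$, $q^{1/2}$ and $\lambda$ may be treated as independent variables.

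Comparing coefficients of $U^\kappa\lambda^0$, we find that $g$ is a linear combination of the products $\tilde\wp(0)^i\tilde\wp''(0)^j$ with $2i+4j=\kappa$. These are modular forms of weight $\kappa$ for $\Gamma^0(2)$, which is the stabilizer of the half-period $\pi i\tau$. Dividing by $\eta^{24(N-\chi)}$ proves the proposition. ∎

Replacing $H$ by $4H$ merely reindexes the series (1.1). We therefore assume from now on that $H$ is divisible by $4$, and we put $d=H^2$. Then $\mu$ is an integer. Tensoring with $H$ shows that $\Theta_\mu$ depends only on $\mu$ modulo $d$.

Let $\varrho$ be the Weil representation of $\mathrm{Mp}_2(\mathbb Z)$ under which the vector $\big(\sum_{n\equiv\mu\ (d)}q^{n^2/2d}\big)_{\mu\bmod d}$ has weight $1/2$. Let $\varepsilon$ be the multiplier of $\eta$.

**Theorem 5.3.** *In every characteristic, $(\Theta_\mu)_{\mu\bmod d}$ is a holomorphic modular form of weight $(c_2-3)/2$ and type $\varrho\otimes\varepsilon^{-3K^2}$, with coefficients in $CH^{\chi-1}(B)$. In particular, each $\Theta_\mu$ is modular for a congruence subgroup, and its coefficients span a finite-dimensional space.*

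*Proof.* The space of such modular forms is finite-dimensional, so we may first apply a linear functional on $CH^{\chi-1}(B)$.

Consider the theta functions $\phi(x)=\sum_{\mu\in\mathbb Z}\phi_\mu q^{\mu^2/2d}e^{\mu x}$ with $\phi_{\mu+d}=\phi_\mu$. For such a function put

$$(\Theta,\phi)=\sum_{\mu\bmod d}\Theta_\mu\phi_\mu .$$

After smooth projective base changes, blow up $X$ successively along $r$ sections. Call the result $\hat X$, and let $e_1,\dots,e_r$ be the total transforms of the exceptional divisors. Then $\operatorname{Pic}_{\hat X/B}=\operatorname{Pic}_{X/B}\times\mathbb Z^r$. The virtual classes and $\chi$ are unchanged, while $\hat K^2=K^2-r$.

Choose integers $k_i,w_i$ with $\sum k_i^2=d$ and $\sum k_iw_i=2$. Proposition 5.2 applies on $\hat X$ to

$$F=H-\sum k_ie_i,\qquad W=\sum w_ie_i.$$

Indeed, $F$ is isotropic and $FH>0$, so $F$ has positive degree for every polarization of $\hat X$.

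The classes in $\Theta_{F,W}$ have the form $\xi=\beta-K/2-\sum n_ie_i$, with $n_i\in\mathbb Z+(1+w_i)/2$. The condition $\xi F=0$ reads $\mu=\sum k_in_i$, and tensoring with $F$ adds $d$ to $\mu$. Moreover,

$$\chi(2\xi)\equiv\chi+K^2+\beta K+\sum(2n_i^2+n_i)\pmod2.$$

Consequently,

$$\Theta_{F,W}=\pm\Big(\Theta,\ \prod_{w_i\text{ even}}\vartheta_1(k_ix)\prod_{w_i\text{ odd}}\vartheta_4(k_ix)\Big).\tag{5.4}$$

We make two kinds of choices.

- Take $r=d$ and all $k_i=1$, with exactly $2j$ of the $w_i$ odd, where $0\le j\le d/2$.
- Take $r=d-3$ and $(k_i)=(2,1,\dots,1)$, with $w_1$ even and exactly $2j$ of the $w_i$ odd, where $0\le j\le d/2-2$.

In each case we can arrange $\sum k_iw_i=2$, and we have $W^2\equiv-2j\pmod4$. Multiply the product in (5.4) by $\eta^{-3r}(\eta^3/\vartheta_4(0))^{2j}$. By (4.4) the result is, up to sign,

$$(\vartheta_1/\eta^3)^d\,(\wp-\tilde\wp(0))^j\qquad\text{or}\qquad(\vartheta_1/\eta^3)^d\,\wp'\,(\wp-\tilde\wp(0))^j,$$

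respectively. For $\Gamma^0(2)$, the form $\tilde\wp(0)$ has weight $2$. The form $(\eta^3/\vartheta_4(0))^4$ has weight $4$ and no zero in the upper half-plane.

Now let $\psi$ be one of the $d$ functions

$$(\vartheta_1/\eta^3)^d\,\wp^j\quad(0\le j\le d/2),\qquad(\vartheta_1/\eta^3)^d\,\wp'\wp^j\quad(0\le j\le d/2-2).\tag{5.5}$$

These are weak Jacobi forms of index $d/2$ for $SL_2(\mathbb Z)$, of weights $2j-d$ and $2j+3-d$. By Proposition 5.2 and the preceding paragraph,

$$g_\psi=\eta^{3K^2}(\Theta,\psi)$$

is weakly holomorphic for $\Gamma^0(2)$, of weight $6\chi-2+K^2+\operatorname{wt}\psi$.

The exponents of $q$ in $g_\psi$ are integers, because

$$\frac{K^2}{8}-\frac{(\beta-K/2)^2}{2}=-\frac{\beta(\beta-K)}{2}\in\mathbb Z .$$

The group $\Gamma^0(2)$ and the translation $\tau\mapsto\tau+1$ generate $SL_2(\mathbb Z)$. Hence $g_\psi$ is modular for the full modular group.

For every $\tau$, the functions (5.5) form a basis of the space of theta functions considered above. The matrix $(\psi_\mu)$ is therefore invertible throughout the upper half-plane. By the theta decomposition of Jacobi forms [EZ, §5], each row $(\psi_\mu)_\mu$ transforms with weight $\operatorname{wt}\psi-\frac12$ under the dual of $\varrho$.

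Inverting this matrix shows that $(\eta^{3K^2}\Theta_\mu)_\mu$ is holomorphic on the upper half-plane. It also shows that this vector transforms under $\varrho$ with weight $6\chi+K^2-\frac32$. Thus $(\Theta_\mu)_\mu$ has the stated type, and its weight is

$$6\chi-\tfrac12K^2-\tfrac32=\tfrac12(c_2-3).$$

It is holomorphic at the cusp because the exponents in (1.1) are non-negative. ∎

The weight remembers the Euler number, whereas the Fourier coefficients involve only line bundles. Comparing the two gives the application announced in the introduction.

**Corollary 5.4.** *Suppose that every fibre has trivial group scheme $\operatorname{Pic}^\tau$, that $B$ is projective of dimension $p_g\ge1$, and that $\deg c_{p_g}(R^2\pi_*\mathcal O_X)\ne0$. Then either some closed fibre has larger Picard number than the geometric generic fibre, or every geometric fibre has $\rho=b_2$.*

*Proof.* Suppose that the Picard number is constantly $\rho$. After an alteration of $B$, we may assume that the Néron–Severi lattice $N$ of the geometric generic fibre is generated by line bundles on $X$. The Picard group of every closed fibre then lies between $N$ and its dual lattice $N^\vee$.

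For $\beta\in N^\vee$, let $n(\beta)$ be the sum of $\deg Z_P$ over the components of class $\beta$. This function is invariant under translation by $N$. The only component of class zero is the zero section, so $n(0)=\deg c_{p_g}(R^2\pi_*\mathcal O_X)\neq0$.

It follows that each $\deg\Theta_\mu$ is a finite linear combination of theta series of cosets of the definite lattice $2N\cap H^\perp$. It is therefore modular of weight $(\rho-1)/2$.

Choose $H$ to be a multiple of $K+2A$, with $A$ sufficiently ample. For $\mu=(K/2+A)H$, the constant term of $\deg\Theta_\mu$ is $\pm n(K+A)=\pm n(0)\ne0$. A non-zero modular form has only one weight, so Theorem 5.3 gives $\rho-1=c_2-3$. Since $b_1=0$, this means $\rho=b_2$. ∎
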